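\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}[1]{\boldsymbol{#1}}
\newcommand{\ph}{\bd{\phi}}
\newcommand{\Q}{\bd{Q}}
\newcommand{\JJ}{\bd{J}}
\newcommand{\bL}{\bd{L}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Good Boussinesq solitary waves of arbitrary speed]{On asymptotic stability of Good Boussinesq solitary waves of arbitrary speed, and of their sums}
\author{Claude}
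\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional generalized Good Boussinesq equation with a power nonlinearity $p>1$ in the energy space $H^1\times L^2$. Its solitary waves have speeds $c\in(-1,1)$ and are orbitally stable when $c^2>\frac{p-1}4$. For one stable wave, convergence on bounded intervals around the wave was proved by Maul\'en and Mu\~noz in part of this range, and by Bae, Cuccagna, Del Santo and Maeda in all of it. We prove, for every $p>1$, that a solution which stays $\delta$-close to a sum of well separated solitary waves with arbitrary increasing speeds (stable, critical or unstable) converges to such a sum uniformly in the expanding cone $|x|\le\beta t$. One can take any $\beta<1$ if $p\ge5$, and any $\beta<1-C\delta^{4(p-1)/(5-p)}$ if $p<5$, where the exponent is optimal. For $p>7$ the remainder scatters in the energy space. We show that sums of stable waves are orbitally stable, so that for them the result is unconditional. Near a wave with $c^2<\frac{p-1}4$, the data to which it applies form a Lipschitz hypersurface. The proof rests on a virial identity for the dual system whose main term is a sum of squares for all $p$ and $c$.
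\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
This paper concerns real-valued solutions of the generalized Good Boussinesq (GB) equation
\[
\partial_t^2\phi+\partial_x^4\phi-\partial_x^2\phi+\partial_x^2 f(\phi)=0,\qquad x\in\R .
\]
Throughout, $p>1$ and either $f(s)=|s|^{p-1}s$ or $f(s)=|s|^p$. The second choice includes the classical model $f(s)=s^2$. We use the first order form for $\ph=(\phi_1,\phi_2)$,
\begin{equation}\label{GB}
\partial_t\ph=\A_0\ph-\partial_x\big(0,f(\phi_1)\big),\qquad \A_0\ph:=\partial_x\big(\phi_2,\ \phi_1-\partial_x^2\phi_1\big).
\end{equation}
Let $F(s)=\int_0^sf$ and $e(\ph)=\phi_1^2+(\partial_x\phi_1)^2+\phi_2^2$. The energy and the momentum are
\[
E[\ph]=\int\Big(\frac12e(\ph)-F(\phi_1)\Big),\qquad P[\ph]=\int\phi_1\phi_2 .
\]
The energy space is $X=H^1\times L^2$, with $\|\ph\|^2=\int e(\ph)$, and $e^{t\A_0}$ is a unitary group on it. For each datum in $X$, \eqref{GB} has a unique maximal solution which is continuous with values in $X$. The local existence time depends only on the norm of the datum, the solution depends continuously on the datum, and $E$ and $P$ are conserved. See \cite{BS,Linares}, and \cite[Theorem 1.1]{BCDM} for a proof covering both nonlinearities and all $p>1$.

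For $|c|<1$ and $\gamma=\sqrt{1-c^2}$, the system has the solitary wave $\Q_c(x-ct)$, where
\[
\Q_c=(Q_c,-cQ_c),\qquad Q_c(x)=\Big(\frac{(p+1)\gamma^2}{2}\sech^2\frac{(p-1)\gamma x}{2}\Big)^{\frac1{p-1}} .
\]
Bona and Sachs \cite{BS} proved orbital stability for $c^2>\frac{p-1}4$. For the odd nonlinearity, instability was proved by Liu \cite{Liu} if $c^2<\frac{p-1}4$, and by Li, Ohta, Wu and Xue \cite{LOWX} at the critical speed $c^2=\frac{p-1}4$. Alvarez and Esfahani \cite{AE} constructed pure multi-solitons.

The study of asymptotic stability is recent. Mu\~noz, Poblete and Pozo \cite{MPP} used virial estimates to obtain decay of small solutions. Maul\'en \cite{Mau} constructed, for $p\ge2$ and even-odd data, a manifold on which the standing wave $\Q_0$ is asymptotically stable. Li, Wang and Zhang \cite{LWZ} described the even-odd dynamics off this manifold for large $p$. Moving waves were first treated by Maul\'en and Mu\~noz \cite{MM}. For $2\le p<5$ and $|c|$ above a threshold $c_+(p)\ge\frac12\sqrt{p-1}$, they showed that solutions starting near $\Q_c$ satisfy
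\begin{equation}\label{old}
\lim_{t\to+\infty}\|\phi_1(t,\cdot+\rho(t))-Q_{c^+}\|_{L^\infty(I)}=0\quad\text{for every bounded interval } I,
\end{equation}
for some speed $c^+$ and shift $\rho$. Bae, Cuccagna, Del Santo and Maeda \cite{BCDM} combined a virial inequality with Kato smoothing. They obtained \eqref{old}, and the time integrability of the local energy of the perturbation, for all $1<p<5$ and $c^2>\frac{p-1}4$. To our knowledge this is the best available result. It concerns a single wave of stable speed, and a region of fixed size around that wave.

We remove these three restrictions. Fix $n\ge1$ and speeds
\begin{equation}\label{speeds}
-1<c_1^0<\dots<c_n^0<1 ,
\end{equation}
and consider the open set
\[
\U(\delta,L)=\Big\{\ph\in X:\ \Big\|\ph-\sum_{j=1}^n\Q_{c_j^0}(\cdot-x_j)\Big\|<\delta\ \text{ for some $x_1,\dots,x_n$ with } x_{j+1}-x_j>L\Big\}.
\]
If $n=1$ we write $\U(\delta)$, and $L=+\infty$ in all the estimates.

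\begin{thm}\label{MT}
Let $p>1$ and assume \eqref{speeds}. There exist $\delta_0,L_0,C_0>0$ with the following property. Let $0<\delta\le\delta_0$, and set
\begin{equation}\label{beta}
\beta_\delta=1-C_0\delta^{\frac{4(p-1)}{5-p}}\quad\text{if }p<5,\qquad \beta_\delta=1\quad\text{if }p\ge5 .
\end{equation}
Let $\ph$ be a solution of \eqref{GB} such that $\ph(t)\in\U(\delta,L_0)$ for all $t\ge0$. Then there are speeds $c_j^+\in(-\beta_\delta,\beta_\delta)$ with $|c_j^+-c_j^0|\le C_0\delta$, and $C^1$ shifts $\rho_j$ with $\rho_j'(t)\to c_j^+$, such that
\[
\bd r(t)=\ph(t)-\sum_{j=1}^n\Q_{c_j^+}(\cdot-\rho_j(t))
\]
satisfies the following for every $0<\beta<\beta_\delta$.
\begin{enumerate}
\item[$(i)$] $\bd r(t_k,\cdot+x_k)\rightharpoonup0$ in $X$ whenever $t_k\to+\infty$ and $|x_k|\le\beta t_k$. In particular,
\begin{equation}\label{AS}
\lim_{t\to+\infty}\|r_1(t)\|_{L^q(|x|\le\beta t)}=0,\qquad 2<q\le\infty .
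\end{equation}
\item[$(ii)$] There is a set $\mathcal T\subset[1,\infty)$ with $\int_{\mathcal T}\frac{dt}t<\infty$ such that
\[
\lim_{t\to+\infty,\ t\notin\mathcal T}\|\bd r(t)\|_{(H^1\times L^2)(|x|\le\beta t)}=0 .
\]
\item[$(iii)$] If $p>7$, then $\|\bd r(t)-e^{t\A_0}\bd r_+\|\to0$ for some $\bd r_+\in X$, and $(ii)$ holds with $\mathcal T=\emptyset$.
\end{enumerate}
\end{thm}

The next two results identify data for which the hypothesis holds. When all speeds are stable, it is enough to assume it at $t=0$. The waves may travel in either direction.

\begin{thm}\label{MT2}
Let $1<p<5$, and assume \eqref{speeds} with $(c_j^0)^2>\frac{p-1}4$ for all $j$. There are $C,\kappa>0$ such that, for $\delta$ small and $L$ large, every solution with $\ph(0)\in\U(\delta,L)$ exists for all $t\geq0$ and satisfies
\[
\ph(t)\in\U\big(C(\delta+e^{-\kappa L}),L/2\big),\qquad t\ge0 .
\]
Hence the conclusions of Theorem \ref{MT} hold, with $C(\delta+e^{-\kappa L})$ in place of $\delta$.
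\end{thm}

\begin{thm}\label{MT3}
Let $p>1$, $n=1$, and let $c=c_1^0$ satisfy $c^2<\frac{p-1}4$. There exist a decomposition $X=X_{cs}\oplus\R\bd Y_+$ with $X_{cs}$ closed, constants $\eta_0,\delta_1,C>0$, and a Lipschitz function
\[
\Gamma:\{\bd h\in X_{cs}:\|\bd h\|<\eta_0\}\to(-2\eta_0,2\eta_0),\qquad \Gamma(\bd h)=o(\|\bd h\|)\ \text{ as }\bd h\to0,
\]
such that the solution with datum $\Q_c+\bd h+s\bd Y_+$, where $\bd h\in X_{cs}$, $\|\bd h\|<\eta_0$ and $|s|<2\eta_0$, behaves as follows.
\begin{enumerate}
\item[$(a)$] If $s=\Gamma(\bd h)$, it stays within distance $C\|\bd h\|$ of the translates of $\Q_c$ for all $t\ge0$, and the conclusions of Theorem \ref{MT} hold.
\item[$(b)$] If $s\ne\Gamma(\bd h)$, it leaves $\U(\delta_1)$ at some positive time.
\end{enumerate}
\end{thm}

Theorem \ref{MT} is new already for one stable wave. Unlike \eqref{old}, the limit \eqref{AS} excludes any additional localized structure, such as a small breather, anywhere in the cone. The cone is essentially the largest possible. Linear waves have group velocities of modulus at least $1$, and for $p<5$ a perturbation of size $\delta$ can contain a small solitary wave with $1-|c|\sim\delta^{4(p-1)/(5-p)}$. In Subsection \ref{sharp} we deduce from Theorem \ref{MT2} that the exponent in \eqref{beta} cannot be increased.

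The unstable moving waves and the critical speed are both listed as open problems in \cite{MM}. Theorem \ref{MT3} solves the first one, with no symmetry assumption. At the critical speed, Theorem \ref{MT} gives a dichotomy: a solution either leaves a fixed neighborhood of the translates of $\Q_c$, or converges to a solitary wave of well-defined limit speed.

Two questions remain open. We do not know whether the set $\mathcal T$ can be removed when $p\le7$, and we do not describe solutions after they leave $\U(\delta_0,L_0)$.

\subsection{Main difficulties}
We follow the scheme of two virial estimates of Kowalczyk, Martel and Mu\~noz \cite{KMM}. The form of the two functionals and the transformed variable for GB come from \cite{Mau,MM}. Holmer and Malik \cite{HM} recently used a scheme of this type for gray solitons. The following points require other arguments.

\medskip\noindent
{\it Positivity for all speeds.} Let $\bd v$ be the perturbation and $\bL$ the Hessian of $E+cP$ at $\Q_c$. The threshold $c_+(p)$ in \cite{MM} comes from the virial form of $\bd z=\bL\bd v$, which has a negative direction. We use instead the weight $\mu=-Q_c'/Q_c$, introduced for generalized KdV equations by Martel \cite{Martel} and by Martel and Merle \cite{MaMe}. For the GB system it produces the form
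\[
\int\mu'\Big((z_1+cz_2)^2+3(\partial_yz_2+\mu z_2)^2\Big),
\]
which is nonnegative for all $p$ and $c$. We only need to know its kernel. The variable $\bL\bd v$ is also used in \cite{BCDM}, to exclude embedded eigenvalues.

\medskip\noindent
{\it The critical speed.} The orthogonality conditions of \cite{MM,BCDM} degenerate when $\frac{d}{dc}P[\Q_c]=0$. We use compactly supported ones, which never degenerate, but then $c'(t)$ is only linear in $\bd v$. As in \cite{MaMe}, its contribution to the second virial cancels, because $\bL(\mu\Q_c)=0$. The convergence of $c(t)$ is recovered afterwards from that of $P[\Q_{c(t)}]$.

\medskip\noindent
{\it Two directions of propagation.} There is no analogue for GB of the monotonicity of mass in KdV. However, the momentum to the right of a curve with slope in $(-1,1)$ is almost decreasing. The same mechanism is at work for the Gross--Pitaevskii equation \cite{BGS}. It allows us to prove Theorem \ref{MT2} by the method of Martel, Merle and Tsai \cite{MMT1,MMT2}. Since the momentum density has no sign, monotonicity alone gives no decay. We obtain \eqref{AS} from the flux through a curve chosen to pass through a given sequence of points $(t_k,x_k)$.

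\medskip\noindent
{\it Comparison of two solutions.} Different shifts cause a loss of one derivative, a known obstacle in the construction of invariant manifolds \cite{NS,JLZ}. Moreover, $f'$ is not Lipschitz if $p<2$. We avoid both problems by measuring differences in $L^2\times H^{-1}$.

\subsection{Organization of this work}
Section \ref{S2} contains the preliminaries and the proof of Theorem \ref{MT2}. The two virial estimates near a wave are proved in Sections \ref{S3} and \ref{S4}, and the one in the cone in Section \ref{S5}. Section \ref{S6} gives the estimate that links the first two. Theorems \ref{MT} and \ref{MT3} are proved in Sections \ref{S7} and \ref{S8}. The virial identities are verified in the appendix.

\section{Spectral facts, modulation and orbital stability}\label{S2}

We write $\ip{\cdot}{\cdot}$ for the $L^2$ pairing and set $\nu=\min(1,p-1)$. Unless indicated otherwise, constants depend only on $p$ and on the speeds \eqref{speeds}.

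\subsection{The linearized problem}
Let $\Lambda=\partial_c$ and
\[
\JJ=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \LL_c=-\partial_y^2+1-c^2-f'(Q_c),\qquad \bL_c=\begin{pmatrix}\LL_c+c^2&c\\c&1\end{pmatrix}.
\]
The profile $\Q_c$ is a critical point of $E+cP$, with Hessian $\bL_c$. Differentiation in $y$ and in $c$ gives
\begin{equation}\label{ker}
\bL_c\Q_c'=0,\qquad \bL_c\Lambda\Q_c=-\JJ\Q_c .
\end{equation}
The momentum $m(c)=P[\Q_c]=-c\gamma^{\frac{5-p}{p-1}}\|Q_0\|_{L^2}^2$ satisfies
\begin{equation}\label{mprime}
m'(c)=\ip{\JJ\Q_c}{\Lambda\Q_c}=\frac{4c^2-(p-1)}{p-1}\,\gamma^{\frac{7-3p}{p-1}}\|Q_0\|_{L^2}^2 .
\end{equation}
Set $\qq_c(\bd h)=\ip{\bL_c\bd h}{\bd h}=\ip{\LL_ch_1}{h_1}+\|h_2+ch_1\|_{L^2}^2$. Then $\qq_c(\Lambda\Q_c)=-m'(c)$. We call a quadratic form \emph{Lorentzian} if a linear homeomorphism onto $\R\times H$, with $H$ a Hilbert space, transforms it into $(s,k)\mapsto-s^2+\|k\|_H^2$.

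\begin{lem}\label{lor}
The form $\qq_c$ is Lorentzian on $X/\R\Q_c'$. In this space:
\begin{enumerate}
\item[$(i)$] $\qq_c$ is coercive on the $\qq_c$-orthogonal complement of any vector with $\qq_c<0$;
\item[$(ii)$] $\qq_c$ is Lorentzian on the $\qq_c$-orthogonal complement of any vector with $\qq_c>0$;
\item[$(iii)$] two independent vectors with $\qq_c=0$ are not $\qq_c$-orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
The essential spectrum of $\LL_c$ is $[\gamma^2,\infty)$, and its zero mode $Q_c'$ vanishes exactly once. By Sturm theory, $\LL_c$ has one simple negative eigenvalue and kernel $\R Q_c'$, and it is $H^1$-coercive on the complement of these two modes. This gives the first claim. If $(s,k)$ is orthogonal to $(1,k_0)$, then $s=(k,k_0)_H$. The Cauchy--Schwarz inequality gives $(i)$ when $\|k_0\|_H<1$, and its equality case gives $(iii)$. For $(ii)$, the projection of a negative vector on the complement of a positive vector is negative, and we apply $(i)$ to this projection.
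\end{proof}

We write the nonlinear terms using
\[
N(R,s)=f(R+s)-f(R)-f'(R)s,\qquad W(R,s)=\int_0^s\tau f'(R+\tau)\,d\tau .
\]
The function $f'$ is locally $\nu$-H\"older. For $R\ge0$ and $s$ in bounded sets,
\begin{equation}\label{NL}
|N|\lesssim|s|^{1+\nu},\quad R\,|f'(R+s)-f'(R)|\lesssim R^\nu|s|,\quad R\,|N|\lesssim R^\nu s^2,\quad |W|\lesssim R^\nu s^2+|s|^{p+1}.
\end{equation}
For the second bound with $p<2$, use the mean value theorem if $|s|\le R/2$, and $R|s|^{p-1}\lesssim R^{p-1}|s|$ otherwise. The third bound follows from the second by integration.

The following identity will be used with $R=0$, with one wave, and with the sum of all waves.

\begin{lem}\label{virial}
Let $R\in C(I;H^1)$ and $\bd u,\bd M\in C(I;X)$ satisfy
\begin{equation}\label{equ}
\partial_t\bd u=\A_0\bd u-\partial_x\big(0,f(R+u_1)-f(R)\big)+\bd M .
\end{equation}
If $\partial_t\psi$ and $\partial_x^k\psi$, $0\le k\le3$, are bounded and continuous, then
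\begin{equation}\label{vir}
\begin{aligned}
\frac d{dt}\int\psi u_1u_2={}&\int\partial_t\psi\,u_1u_2-\frac12\int\partial_x\psi\,\big(u_2^2+u_1^2+3(\partial_xu_1)^2\big)+\frac12\int\partial_x^3\psi\,u_1^2\\
&+\int\partial_x\psi\,W(R,u_1)-\int\psi\,\partial_xR\,N(R,u_1)+\ip{\psi\JJ\bd u}{\bd M}.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\subsection{Modulation}
Set
\[
\kappa=\frac\nu{10}\min_j\sqrt{1-(c_j^0)^2},\qquad \bar c=\frac12\big(1+\max_j|c_j^0|\big),\qquad \sigma=\frac12\min_j(c_{j+1}^0-c_j^0),
\]
with $\sigma=1$ if $n=1$. For $c$ near one of the $c_j^0$, the functions $Q_c^\nu$ and $\Q_c$, and all derivatives of $\Q_c$ in $(c,y)$, are $O(e^{-9\kappa|y|})$. Also $|Q_c'|\le Q_c$.

The function $\Q_c'$ is odd and $\Lambda\Q_c=(\Lambda Q_c,-Q_c-c\Lambda Q_c)$ is even, and neither vanishes identically on $(-1,1)$. Thus we can fix $\bd Z_1^j,\bd Z_2^j\in C_c^\infty((-1,1);\R^2)$ such that
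\[
\bd Z_1^j\text{ is odd},\qquad \bd Z_2^j\text{ is even},\qquad \ip{\Q_{c_j^0}'}{\bd Z_1^j}=\ip{\Lambda\Q_{c_j^0}}{\bd Z_2^j}=1 .
\]
Define
\begin{equation}\label{K}
K^j(\bd v)=\int e^{-2\kappa|y|}v_1^2+\sum_{k=1,2}\Big|\int v_2\,\partial_y\bd Z_k^j\Big|^2 .
\end{equation}

\begin{lem}\label{mod}
Let $\delta$ be small and $L$ large, and let $\ph$ be a solution with values in $\U(\delta,L)$ on $[0,T]$. There are $C^1$ functions $c_j(t),\rho_j(t)$, which are continuous functions of $\ph(t)\in X$ alone, such that
\begin{equation}\label{orth}
\bd v^j(t,y):=\ph(t,y+\rho_j(t))-\Q_{c_j(t)}(y)\quad\text{satisfies}\quad\ip{\bd v^j}{\bd Z_1^j}=\ip{\bd v^j}{\bd Z_2^j}=0 .
\end{equation}
Write $a_j=\rho_j'-c_j$, $b_j=c_j'$, $\bd u=\ph-\sum_j\Q_{c_j}(\cdot-\rho_j)$, and $\ell=\min_j(\rho_{j+1}-\rho_j)$, with $\ell=+\infty$ if $n=1$. Then
\begin{gather}
\|\bd u\|+|c_j-c_j^0|+|a_j|+|b_j|\lesssim\delta+e^{-\kappa\ell(t)},\qquad a_j^2+b_j^2\lesssim K^j(\bd v^j),\label{modest}\\
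|\rho_j'|\le\bar c,\qquad \ell(t)\ge\ell(0)+\sigma t\ge L-1+\sigma t.\label{sep}
\end{gather}
\end{lem}

\begin{proof}
Let $(x_j)$ be as in the definition of $\U(\delta,L)$. By parity, \eqref{orth} means that
\[
\ip{\ph(t)}{\bd Z_1^j(\cdot-\rho_j)}=0,\qquad \ip{\Q_{c_j}}{\bd Z_2^j}=\ip{\ph(t)}{\bd Z_2^j(\cdot-\rho_j)} .
\]
In fixed small neighborhoods of $x_j$ and $c_j^0$, the left-hand sides have derivatives close to $1$ in $\rho_j$ and $c_j$ respectively. So there is a unique solution there, and $|\rho_j-x_j|+|c_j-c_j^0|\lesssim\delta+e^{-\kappa\ell}$. This also bounds $\|\bd u\|$.

The solution does not depend on the choice of $(x_j)$. Indeed, if $(x_j')$ is another choice, the two sums of profiles are $O(\delta)$-close in $L^\infty$. Hence each $x_j$ is at bounded distance from some $x_k'$, the ordering forces $k=j$, and then $x_j-x_j'$ is small. The parameters are $C^1$ because $(t,\rho)\mapsto\ip{\ph(t)}{\bd Z_k^j(\cdot-\rho)}$ is $C^1$.

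Dropping the index $j$, we find from \eqref{GB} that
\begin{equation}\label{eqv}
\partial_t\bd v=\partial_y\JJ\bL_c\bd v+a(\Q_c'+\partial_y\bd v)-b\Lambda\Q_c-\partial_y\big(0,N(Q_c,v_1)\big).
\end{equation}
Pairing with $\bd Z_1$ and $\bd Z_2$ gives a linear system for $(a,-b)$ whose matrix is close to the identity. Its right-hand side is bounded by a multiple of $\|v_1\|_{L^2(-1,1)}+\sum_k|\int v_2\bd Z_k'|$. This completes the proof of \eqref{modest}, and \eqref{sep} follows.
\end{proof}

Let $R_j=Q_{c_j}(\cdot-\rho_j)$ and $\bd M_j=(a_j\Q_{c_j}'-b_j\Lambda\Q_{c_j})(\cdot-\rho_j)$. Then $\bd v^j(\cdot-\rho_j)$ solves \eqref{equ} with $(R,\bd M)=(R_j,\bd M_j)$, and $\bd u$ solves \eqref{equ} with
\begin{equation}\label{RM}
R=\sum_jR_j,\qquad \bd M=\sum_j\bd M_j-\Big(0,\sum_j\big(f'(R)-f'(R_j)\big)\partial_xR_j\Big).
\end{equation}
The last sum is $O(\sum_{j\ne k}R_jR_k^\nu)$. Hence
\begin{equation}\label{Mest}
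e(\bd M)^{1/2}\lesssim\sum_j\big(|a_j|+|b_j|+e^{-\kappa\ell}\big)e^{-8\kappa|x-\rho_j|}.
\end{equation}

\subsection{Orbital stability}
We prove the orbital stability claim of Theorem \ref{MT2}. Its last sentence will then follow from Theorem \ref{MT}. Here $m'(c_j^0)>0$, so by \eqref{ker} and Lemma \ref{lor}$(i)$ there is $\lambda_0>0$ such that
\begin{equation}\label{coer}
\lambda_0\|\bd h\|^2\le\qq_{c_j^0}(\bd h)+\lambda_0^{-1}\big(\ip{\bd h}{\bd Z_1^j}^2+\ip{\bd h}{\JJ\Q_{c_j^0}}^2\big),\qquad\bd h\in X .
\end{equation}
Let $\alpha=\delta+e^{-\kappa L}$. Suppose that $\ph(t)\in\U(\delta_*,L/2)$ on $[0,T]$, where $\delta_*$ is a small fixed number, and put
\[
\bd w=\ph-\sum_j\Q_{c_j^0}(\cdot-\rho_j),\qquad w_T=\sup_{[0,T]}\|\bd w\|,\qquad \theta=w_T^\nu+L^{-1}.
\]
By Lemma \ref{mod}, $\|\bd w(0)\|\lesssim\alpha$, $\ell(t)\ge L-1+\sigma t$, and $\theta$ is small with $\delta_*$ and $L^{-1}$. We show that $w_T\lesssim\alpha$. The claim then follows by continuity and the local theory.

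\subsection*{Step 1} Monotonicity. Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac13]$ and to $\frac\pi2$ on $[\frac23,\infty)$. Set $\Theta_1=\frac\pi2$, $\Theta_{n+1}=0$, and
\[
\Theta_j=\Theta\Big(\frac{x-\rho_{j-1}}{\rho_j-\rho_{j-1}}\Big)\quad(2\le j\le n),\qquad \psi_j=\sin^2\Theta_j,\qquad I_j=\int\psi_j\phi_1\phi_2 .
\]
On the support of $\partial_x\psi_j$, the function $-\partial_t\psi_j$ equals $\partial_x\psi_j$ times a convex combination of $\rho_{j-1}'$ and $\rho_j'$. Thus $|\partial_t\psi_j|\le\bar c\,\partial_x\psi_j$. On that set $\phi_1$ is $O(w_T+\alpha)$ in $L^2\cap L^\infty$. Lemma \ref{virial} with $R=0$ gives
\[
I_j'\le-\int\partial_x\psi_j\Big(\frac{1-\bar c}2-C|\phi_1|^{p-1}\Big)\phi_1^2+\frac12\int\partial_x^3\psi_j\,\phi_1^2\le C\ell^{-3}(w_T^2+\alpha^2).
\]
Hence $d_j(t)=I_j(0)-I_j(t)$ satisfies $d_1=d_{n+1}=0$ and
\begin{equation}\label{mono}
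d_j\ge-CL^{-2}(w_T^2+\alpha^2).
\end{equation}

\subsection*{Step 2} Energy estimate. Let $\chi_j=\sin\Theta_j\cos\Theta_{j+1}$. Then $\chi_j^2=\psi_j-\psi_{j+1}$, $\sum\chi_j^2=1$, $|\partial_x\chi_j|\lesssim L^{-1}$, and $\chi_j=1$ for $|x-\rho_j|\le\ell/3$. Put $\bd w^j=(\chi_j\bd w)(\cdot+\rho_j)$, so that $\|\bd w\|^2\le\sum\|\bd w^j\|^2$. We expand around the sum of the profiles. Each profile is a critical point of $E+c_j^0P$, the interactions and the tails cut by $\chi_j$ are $O(e^{-2\kappa\ell})$, and the Taylor remainder is $O(\|\bd w\|^{2+\nu})$. Therefore
\begin{gather}
I_j-I_{j+1}=m(c_j^0)+\ip{\bd w^j}{\JJ\Q_{c_j^0}}+O(\alpha^2+w_T^2),\label{Pj}\\
E[\ph]+\sum_jc_j^0(I_j-I_{j+1})=\sum_j(E+c_j^0P)[\Q_{c_j^0}]+\frac12\sum_j\qq_{c_j^0}(\bd w^j)+O(\alpha^2+\theta w_T^2).\notag
\end{gather}
Compare the second identity at times $0$ and $t$, and sum by parts:
\[
\frac12\sum_j\qq_{c_j^0}(\bd w^j(t))+\sum_{j=2}^n(c_j^0-c_{j-1}^0)\,d_j(t)=O(\alpha^2+\theta w_T^2).
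\]
With \eqref{speeds} and \eqref{mono}, this gives $\sum_j\qq_{c_j^0}(\bd w^j)\le C(\alpha^2+\theta w_T^2)$ and $|d_j|\lesssim\alpha^2+w_T^2$. By \eqref{Pj} at times $0$ and $t$, we get $|\ip{\bd w^j}{\JJ\Q_{c_j^0}}|\lesssim\alpha+w_T^2$. By \eqref{orth} and parity, $|\ip{\bd w^j}{\bd Z_1^j}|\lesssim\alpha$. Now \eqref{coer} yields $w_T^2\lesssim\alpha^2+\theta w_T^2+w_T^4$, and hence $w_T\lesssim\alpha$. \qed

\section{First virial estimate}\label{S3}

In Sections \ref{S3}--\ref{S7}, $\ph$ satisfies the hypothesis of Theorem \ref{MT}, and $\alpha=\delta_0+e^{-\kappa L_0}$. The speeds are arbitrary.

\subsection{Notation for the virial argument}
We fix one wave and omit its index $j$. The symbols $Q,\Q,\Lambda\Q,\LL,\bL$ without a subscript refer to the constant speed $c^0$. For $A\ge A_0:=2/\kappa$, let
\[
\varphi_A(y)=A\tanh\frac yA,\qquad \omega_A=\varphi_A'=\sech^2\frac yA,\qquad \|\bd v\|_A^2=\int\omega_A\,e(\bd v).
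\]
We have $|\varphi_A|\le|y|$, $|\omega_A^{(k)}|\lesssim A^{-k}\omega_A$, $1-\omega_A\le y^2/A^2$ and $\omega_A\ge\omega_{A_0}\ge e^{-\kappa|y|}$. In particular, uniformly in $A$,
\begin{equation}\label{loc}
K(\bd v)^{1/2}+\int e^{-\kappa|y|}|\bd v|\lesssim\|\bd v\|_{A_0}\le\|\bd v\|_A .
\end{equation}
The symbol $g(t)$ denotes any function of the form $Ce^{-t/C}$, where $C$ may depend on all the parameters. It accounts for the other waves. By Lemma \ref{mod}, $\|\bd v\|\lesssim1$, and $|v_1|\lesssim\alpha$ for $|y|\le\ell/2$. For $|y|\ge\ell/2$ we have $\omega_A\le g(t)$ by \eqref{sep}. So for each fixed $s>0$,
\begin{equation}\label{small}
\int\omega_A|v_1|^{2+s}\lesssim\alpha^s\|\bd v\|_A^2+g(t).
\end{equation}

\subsection{The estimate}
Let $\mathcal I=\int\varphi_Av_1v_2$ and $\theta_0=\frac14(1-\bar c)$.

\begin{prop}\label{propI}
There is $C_1>0$, independent of $A$ and $\alpha$, such that for $A$ large and $\alpha$ small,
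\[
\mathcal I'\le-\theta_0\|\bd v\|_A^2+C_1K(\bd v)+g(t).
\]
\end{prop}

\begin{proof}
Lemma \ref{virial} with $\psi=\varphi_A(x-\rho)$ gives
\[
\begin{aligned}
\mathcal I'={}&-\frac12\int\omega_A\big(v_2^2+2\rho'v_1v_2+v_1^2+3(\partial_yv_1)^2\big)+\frac12\int\omega_A''v_1^2\\
&+\int\omega_AW(Q_c,v_1)-\int\varphi_AQ_c'N(Q_c,v_1)+\ip{\varphi_A\JJ\bd v}{a\Q_c'-b\Lambda\Q_c}.
\end{aligned}
\]
Since $|\rho'|\le\bar c$, the first term is at most $-2\theta_0\|\bd v\|_A^2$. The second is $O(A^{-2}\|\bd v\|_A^2)$. By \eqref{NL} and \eqref{small}, the third and fourth are bounded by a multiple of
\[
\int(1+|y|)Q_c^\nu v_1^2+\int\omega_A|v_1|^{p+1}\lesssim K(\bd v)+\alpha^\nu\|\bd v\|_A^2+g(t).
\]
By \eqref{modest} and \eqref{loc}, the last term is $O(K(\bd v)^{1/2}\|\bd v\|_A)$. Young's inequality concludes the proof.
\end{proof}

\section{Transformed system}\label{S4}

With $\gamma=\sqrt{1-(c^0)^2}$, define
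\[
\mu=-\frac{Q'}Q=\gamma\tanh\frac{(p-1)\gamma y}2,\qquad V=f'(Q)=\frac{p(p+1)}{p-1}\,\mu'.
\]
Then $0<\mu'\lesssim e^{-9\kappa|y|}$ and $|V'|+|V''|\lesssim\mu'$. The values of $\mu'$ at two points at distance at most $1$ are comparable, and the same is true of $\omega_A$.

For $0<\eps\le1$, let $S=S_\eps$ be the convolution with a standard smooth, even, nonnegative mollifier supported in $[-\eps,\eps]$. Uniformly in $A$,
\begin{equation}\label{moll}
\int\omega_A|\partial_y^kSh|^2\le C_k\,\eps^{-2k}\int\omega_Ah^2,\qquad k\ge0 .
\end{equation}
We write $C_\eps$ for constants that depend on $\eps$ but not on $A$ or $\alpha$. Set
\[
\bd z=S\bL\bd v,\qquad \mathcal J=\int\omega_A\,\mu\,z_1z_2,\qquad
\mathcal D(\bd z)=\int\mu'\Big((z_1+c^0z_2)^2+3(\partial_yz_2+\mu z_2)^2\Big).
\]

\begin{prop}\label{propJ}
There is $C_2>0$, independent of $\eps$, $A$ and $\alpha$, such that for $\eps$ and $\alpha$ small and $A\ge A_0$,
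\[
\mathcal J'\le-\frac14\mathcal D(\bd z)+\Big(C_2\eps+C_\eps\big(A^{-1}+\alpha^\nu\big)\Big)\|\bd v\|_A^2+g(t).
\]
\end{prop}

The proof is based on the following identity, in which no orthogonality is assumed.

\begin{lem}\label{dual}
If $\bd z\in H^3\times H^3$, then
\[
\ip{\omega_A\mu\JJ\bd z}{\bL\JJ\partial_y\bd z}=-\frac12\mathcal D(\bd z)+O\Big(\frac1A\int\omega_A\big(z_1^2+z_2^2+(\partial_yz_2)^2\big)\Big).
\]
\end{lem}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\subsection{Proof of Proposition \ref{propJ}}
We freeze the speed in \eqref{eqv}:
\[
\partial_t\bd v=\partial_y\JJ\bL\bd v+a\Q'-b\Lambda\Q+\bd G_0+\partial_y\bd G_1,
\]
where
\[
\bd G_0=a(\Q_c'-\Q')-b(\Lambda\Q_c-\Lambda\Q),\qquad \bd G_1=\JJ(\bL_c-\bL)\bd v+a\bd v-\big(0,N(Q_c,v_1)\big).
\]
The operator $\bL_c-\bL$ is the multiplication by a matrix of size $O(\alpha)$. By \eqref{NL}, \eqref{modest}, \eqref{loc} and \eqref{small},
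\begin{equation}\label{G}
\int\omega_A\big(|\bd G_0|^2+|\bd G_1|^2\big)\lesssim\alpha^{2\nu}\|\bd v\|_A^2+g(t).
\end{equation}
Let $h=v_2+c^0v_1$ be the second component of $\bL\bd v$, so that $z_2=Sh$. Applying $S\bL$ and using \eqref{ker}, we obtain the transformed system
\[
\partial_t\bd z=\bL\JJ\partial_y\bd z-\big([S,V]\partial_yh,\,0\big)+b\,S\JJ\Q+S\bL(\bd G_0+\partial_y\bd G_1).
\]
Let $\psi=\omega_A\mu$. Then $\mathcal J'=\ip{\psi\JJ\bd z}{\partial_t\bd z}=J_1+J_2+J_3+J_4$, according to the four terms above.

\subsection*{Step 1} The main term. By Lemma \ref{dual} and \eqref{moll},
\[
J_1\le-\frac12\mathcal D(\bd z)+C_\eps A^{-1}\|\bd v\|_A^2 .
\]

\subsection*{Step 2} The commutator. Since $[S,V]\partial_y=\partial_y[S,V]-[S,V']$,
\[
J_2=\int\partial_y(\psi z_2)\,[S,V]h+\int\psi z_2\,[S,V']h .
\]
The mean value theorem gives the pointwise bound $|[S,V]h|+|[S,V']h|\lesssim\eps\mu'S|h|$. Moreover, $|z_2|\le S|h|$ and $|\partial_yz_2|\le|\partial_yz_2+\mu z_2|+S|h|$. Using \eqref{moll} with $k=0$,
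\[
|J_2|\lesssim\eps\int\mu'\Big((\partial_yz_2+\mu z_2)^2+(S|h|)^2\Big)\lesssim\eps\big(\mathcal D(\bd z)+\|\bd v\|_A^2\big).
\]

\subsection*{Step 3} The scaling term. The operators $S$ and $\bL$ are symmetric, and $\bL(\mu\Q)=-\bL\Q'=0$. Hence
\[
J_3=b\ip{\bd z}{\psi S\Q}=b\,\big\langle\bd v,\ \bL\big(S(\psi S\Q)-\mu\Q\big)\big\rangle .
\]
The function $S(\psi S\Q)-\mu\Q$ and its first two derivatives are $O((\eps+A^{-1})e^{-\kappa|y|})$. By \eqref{modest} and \eqref{loc}, $|J_3|\lesssim(\eps+A^{-1})\|\bd v\|_A^2$.

\subsection*{Step 4} The remainder. By \eqref{moll}, \eqref{G} and $\|\bd v\|\lesssim1$, we have $|J_4|\le C_\eps\alpha^\nu\|\bd v\|_A^2+g(t)$. The sum of the four bounds gives the proposition for small $\eps$. \qed

\section{Estimates in the cone}\label{S5}

We now consider the full remainder $\bd u$ of Lemma \ref{mod}. By \eqref{modest} and \eqref{sep}, $\|\bd u(t)\|\lesssim\delta$ for large $t$. Let
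\[
\mathcal E(t)=\sum_j\|\bd v^j(t)\|_{A_0}^2+e^{-\kappa\ell(t)} .
\]
The difference between $\bd v^j$ and $\bd u(\cdot+\rho_j)$ is the sum of the other waves. Thus
\begin{equation}\label{locu}
\sum_j\Big(a_j^2+b_j^2+\int e^{-\kappa|x-\rho_j|}e(\bd u)\Big)\lesssim\mathcal E(t).
\end{equation}

\begin{prop}\label{propC}
Define $\beta_\delta$ by \eqref{beta}, with $C_0$ large enough, and let $0<\beta<\beta_\delta$. Let $\psi$ be as in Lemma \ref{virial}, with $\partial_x\psi=\chi^2$ and $|\partial_t\psi|\le\beta\chi^2$, where $\chi$, $\partial_x\chi$ and $\partial_x^2\chi$ are bounded. Then, for large $t$,
\[
\frac d{dt}\int\psi u_1u_2\le-\frac{\beta_\delta-\beta}2\int\chi^2e(\bd u)+2\int\big((\partial_x\chi)^2+|\chi\partial_x^2\chi|\big)u_1^2+C\big(\|\psi\|_{L^\infty}+\|\chi\|_{L^\infty}^2\big)\mathcal E(t).
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{virial} with \eqref{RM}. The first line of the right-hand side of \eqref{vir} is at most
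\[
-\frac{1-\beta}2\int\chi^2(u_1^2+u_2^2)-\frac32\int\chi^2(\partial_xu_1)^2+\int\big((\partial_x\chi)^2+\chi\partial_x^2\chi\big)u_1^2 .
\]
By $|\partial_xR|\le R$, \eqref{NL}, \eqref{Mest} and \eqref{locu}, the second line is at most
\[
C_3\int\chi^2|u_1|^{p+1}+C\big(\|\psi\|_{L^\infty}+\|\chi\|_{L^\infty}^2\big)\mathcal E
\]
for a fixed $C_3$. Put $Y=\int\chi^2(\partial_xu_1)^2+\int(\partial_x\chi)^2u_1^2$. It remains to prove
\begin{equation}\label{GN}
C_3\int\chi^2|u_1|^{p+1}\le Y+\frac{1-\beta_\delta}2\int\chi^2u_1^2 .
\end{equation}
As in \cite{Merle}, we have $\|\chi u_1^2\|_{L^\infty}\le\int|\partial_x(\chi u_1^2)|\lesssim\|u_1\|_{L^2}Y^{1/2}$, and so
\[
\int\chi^2u_1^6\le\|u_1\|_{L^2}^2\|\chi u_1^2\|_{L^\infty}^2\le C_4\delta^4Y .
\]
If $p\ge5$, then $|u_1|^{p+1}\le u_1^6$, and \eqref{GN} holds for small $\delta$. If $p<5$, we use $|s|^{p+1}\le\tau^{p-5}s^6+\tau^{p-1}s^2$ with $\tau=(C_3C_4\delta^4)^{1/(5-p)}$. This gives \eqref{GN} as soon as $C_0\ge2C_3(C_3C_4)^{(p-1)/(5-p)}$.
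\end{proof}

\section{Coercivity estimate}\label{S6}

We return to one wave and bound the term $K(\bd v)$ of Proposition \ref{propI}. Note that $K$ is sequentially weakly continuous on the Hilbert space of functions with $\|\bd v\|_{A_0}<\infty$. This follows from Rellich's theorem and from $e^{-2\kappa|y|}\le e^{-\kappa|y|}\omega_{A_0}$.

\begin{lem}\label{comp}
For every $\theta>0$ there are $\eps_\theta,C_\theta>0$ such that, if $0<\eps\le\eps_\theta$ and $\bd v\in X$ is orthogonal to $\bd Z_1$ and $\bd Z_2$,
\[
K(\bd v)\le\theta\|\bd v\|_{A_0}^2+C_\theta\,\mathcal D(S_\eps\bL\bd v).
\]
\end{lem}

\begin{proof}
Otherwise there are $\eps_k\to0$ and $\bd v_k$, orthogonal to $\bd Z_1$ and $\bd Z_2$, with
\[
1=K(\bd v_k)>\theta\|\bd v_k\|_{A_0}^2+k\,\mathcal D(S_{\eps_k}\bL\bd v_k).
\]
A subsequence converges weakly for the norm $\|\cdot\|_{A_0}$. Its limit $\bd v$ is orthogonal to $\bd Z_1$ and $\bd Z_2$, and $K(\bd v)=1$. Also $S_{\eps_k}\bL\bd v_k\to\bd z:=\bL\bd v$ in the sense of distributions. Since $\mu'>0$ everywhere, we get
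\[
z_1+c^0z_2=0,\qquad z_2'+\mu z_2=0 .
\]
Thus $\bd z=s\JJ\Q$ for some $s\in\R$. By \eqref{ker}, $\bd h=\bd v+s\Lambda\Q$ solves $\bL\bd h=0$, that is, $h_2=-c^0h_1$ and $\LL h_1=0$. The Wronskian $h_1Q''-h_1'Q'$ is constant, and it is integrable because $\|\bd h\|_{A_0}<\infty$. So it vanishes, and $\bd v$ is a linear combination of $\Q'$ and $\Lambda\Q$. The orthogonality conditions force $\bd v=0$, which contradicts $K(\bd v)=1$.
\end{proof}

\section{Proof of the Main Theorem}\label{S7}

\subsection{Combining the virial estimates}
Take $\theta=\theta_0/(2C_1)$ in Lemma \ref{comp}, and let $\mathcal H=\mathcal I+4C_1C_\theta\mathcal J$. By Propositions \ref{propI} and \ref{propJ},
\[
\mathcal H'\le-\Big(\frac{\theta_0}2-4C_1C_\theta\big(C_2\eps+C_\eps(A^{-1}+\alpha^\nu)\big)\Big)\|\bd v\|_A^2+g(t).
\]
We fix first $\eps\le\eps_\theta$ small, then $A$ large, and then $\delta_0$ small and $L_0$ large, so that the bracket is at least $\theta_0/4$ for each of the $n$ waves. We also require $\beta_{\delta_0}>\bar c$. The function $\mathcal H$ is bounded, by \eqref{moll} and $\|\bd v\|\lesssim1$. Integrating in time,
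\begin{equation}\label{int}
\int_0^\infty\|\bd v^j(t)\|_A^2\,dt<\infty\quad\text{for all }j,\qquad\text{and so}\qquad\int_0^\infty\mathcal E(t)\,dt<\infty .
\end{equation}

\subsection{Convergence of the speeds}
Fix a wave and a test function $\bd Z\in C_c^\infty$. The function $\ip{\bd v(t)}{\bd Z}$ is square integrable by \eqref{int} and Lipschitz by \eqref{eqv}, so it tends to $0$. Hence $\bd v(t)\rightharpoonup0$ in $X$. It follows that $K(\bd v(t))\to0$, and $a(t)\to0$ by \eqref{modest}.

Next, pair \eqref{eqv} with $\JJ\Q_c$. We have $\ip{\JJ\Q_c}{\partial_y\JJ\bL_c\bd v}=-\ip{\bL_c\Q_c'}{\bd v}=0$ and $\ip{\JJ\Q_c}{\Q_c'}=0$. With \eqref{mprime}, this gives
\[
\frac d{dt}\Big(m(c)+\ip{\JJ\Q_c}{\bd v}\Big)=b\ip{\JJ\Lambda\Q_c}{\bd v}-a\ip{\JJ\Q_c'}{\bd v}+\int Q_c'N(Q_c,v_1).
\]
The right-hand side is $O(\|\bd v\|_A^2)$ by \eqref{NL}, \eqref{modest} and \eqref{loc}, so it is integrable. Since $\ip{\JJ\Q_c}{\bd v}\to0$, the function $m(c(t))$ has a limit. The accumulation points of the continuous function $c(t)$ form an interval on which $m$ is constant. By \eqref{mprime}, $m'$ has at most two zeros, so this interval is a point.

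Thus $c_j(t)\to c_j^+$ and $\rho_j'(t)\to c_j^+$, with $|c_j^+-c_j^0|\lesssim\delta$ by \eqref{modest}. Moreover $\|\bd r(t)-\bd u(t)\|\to0$, so it suffices to prove $(i)$--$(iii)$ for $\bd u$.

\subsection{Convergence in the cone}
Fix $\beta<\beta'<\beta_\delta$.

Suppose that $(i)$ fails. Then there are $\bd Z\in C_c^\infty$, $t_k\to\infty$ and $|x_k|\le\beta t_k$ such that $|\ip{\bd u(t_k)}{\bd Z(\cdot-x_k)}|\ge1$. After passing to a sufficiently sparse subsequence,
\[
|x_{k+1}-x_k|\le\beta(t_{k+1}+t_k)\le\beta'(t_{k+1}-t_k).
\]
Let $\xi$ be the piecewise affine function with $\xi(t_k)=x_k$. On each piece, apply Proposition \ref{propC} with $\beta'$ and
\[
\psi=B\tanh\frac{x-\xi(t)}B,\qquad\chi=\sech\frac{x-\xi(t)}B .
\]
For large $B$ the terms with derivatives of $\chi$ are absorbed. The functional is continuous and bounded, so \eqref{int} gives $\int^\infty\!\int\chi^2e(\bd u)\,dx\,dt<\infty$. Thus $\ip{\bd u(t)}{\bd Z(\cdot-\xi(t))}$ is square integrable. It is also Lipschitz by \eqref{equ}, so it tends to $0$, a contradiction.

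Point evaluation is continuous on $H^1$, so \eqref{AS} follows for $q=\infty$. The other values of $q$ follow by interpolation with the $L^2$ bound.

For $(ii)$, take $\chi_0\in C_c^\infty(-\beta',\beta')$ equal to $1$ on $[-\beta,\beta]$, and let $\psi=\int_{-\infty}^{x/t}\chi_0^2$ for $t\ge1$. Then $\chi=t^{-1/2}\chi_0(x/t)$, $|\partial_t\psi|\le\beta'\chi^2$, and $(\partial_x\chi)^2+|\chi\partial_x^2\chi|=O(t^{-3})$. Proposition \ref{propC} and \eqref{int} give
\[
\int_1^\infty e_\beta(t)\,\frac{dt}t<\infty,\qquad\text{where }e_\beta(t)=\int_{|x|\le\beta t}e(\bd u(t)).
\]
Choose a positive function $\tau(t)\to0$ such that $e_\beta/\tau$ is still integrable for $dt/t$. Then $\mathcal T=\{t\ge1:e_\beta(t)>\tau(t)\}$ has the required properties.

\subsection{Scattering}
Let $p>7$ and $q=p-1>6$. We combine \eqref{int} with Strichartz estimates, in the way local smoothing is used in \cite{Miz}. First,
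\begin{equation}\label{Str}
\big\|(e^{t\A_0}\bd h)_1\big\|_{L^q_tL^\infty_x}\lesssim\|\bd h\| .
\end{equation}
Indeed, this component is a sum of two terms $e^{\pm it\Omega(D)}k_\pm$, with $\|k_\pm\|_{H^1}\lesssim\|\bd h\|$ and $\Omega(\xi)=\xi\sqrt{1+\xi^2}$. We have $\Omega'\ge1$ and $|\Omega''(\xi)|\sim\min(|\xi|,1)$. By van der Corput's lemma, the kernel of the dyadic piece $|\xi|\sim M$ is bounded by $C\min\{M,(\min(M,1)|t|)^{-1/2}\}$. By the $TT^*$ argument and Young's inequality in time, this piece maps $L^2$ to $L^q_tL^\infty_x$ with norm $O(M^{\frac12-\frac2q}\min(M,1)^{-\frac1q})$. After division by $1+M$, these bounds are summable over dyadic $M$ since $q>6$.

Next, let $\zeta=\sum_j\sech\frac{x-\rho_j(t)}B$, with $B\ge A_0$ large. Identity \eqref{vir} for the free flow, with $\psi=B\tanh\frac{x-\rho_j}B$, gives $\int_0^\infty\!\int\zeta^2e(e^{t\A_0}\bd h)\,dx\,dt\lesssim\|\bd h\|^2$. By duality, for every interval $I\subset[0,\infty)$,
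\begin{equation}\label{smooth}
\Big\|\int_Ie^{-s\A_0}\bd G(s)\,ds\Big\|\lesssim\|\bd G/\zeta\|_{L^2(I;X)} .
\end{equation}
The Christ--Kiselev lemma \cite{CK} states that an integral operator which is bounded from $L^2_s$ to $L^q_t$, with $q>2$ and values in Banach spaces, remains bounded when its kernel is restricted to $s<t$. So by \eqref{Str} and \eqref{smooth}, the first component of $\int_{T_0}^te^{(t-s)\A_0}\bd G(s)\,ds$ is bounded in $L^q(T_0,\infty;L^\infty)$ by $C\|\bd G/\zeta\|_{L^2(T_0,\infty;X)}$.

Write \eqref{equ} as $\partial_t\bd u=\A_0\bd u-\partial_x(0,f(u_1))+\bd G$, where
\[
\bd G=\bd M-\Big(0,\ \big(f'(R+u_1)-f'(R)\big)\partial_xR+\big(f'(R+u_1)-f'(u_1)\big)\partial_xu_1\Big).
\]
Then $|\bd G-\bd M|\lesssim R(|u_1|+|\partial_xu_1|)$, so $\|\bd G/\zeta\|^2\lesssim\mathcal E$ by \eqref{Mest} and \eqref{locu}. Also $\|\partial_xf(u_1)\|_{L^2}\lesssim\delta\|u_1\|_{L^\infty}^q$ for large $t$. Taking $T_0$ large and using \eqref{int}, we find that $y(T)=\|u_1\|_{L^q(T_0,T;L^\infty)}$ satisfies $y\le C\delta+C\delta y^q$. By continuity, $y$ is bounded if $\delta_0$ is small. Therefore $\partial_xf(u_1)\in L^1_tL^2_x$, and by \eqref{smooth}, $e^{-t\A_0}\bd u(t)$ converges in $X$.

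Finally, since $\Omega'\ge1$, nonstationary phase and density show that the energy of a free wave in $|x|\le\beta t$ tends to $0$ for $\beta<1$. This proves $(iii)$ and completes the proof of Theorem \ref{MT}. \qed

\subsection{Optimality of the cone}\label{sharp}
Let $p<5$, and let all speeds \eqref{speeds} be stable. As $c\to1$ we have $\|\Q_c\|^2\sim\gamma^{\frac{5-p}{p-1}}$. So for small $\delta$ there is a stable speed $c_{n+1}^0>c_n^0$ with
\[
\|\Q_{c_{n+1}^0}\|=\frac\delta2,\qquad 1-c_{n+1}^0\sim\delta^{\frac{4(p-1)}{5-p}} .
\]
By Theorem \ref{MT2} for $n+1$ waves, there are solutions that stay as close as we wish to well separated sums of these $n+1$ waves. They remain in the set $\U(\delta,L_0)$ associated with the first $n$ waves. By Theorem \ref{MT} for $n+1$ waves, the last wave persists, and we can arrange that its limit speed satisfies $1-c_{n+1}^+\ge\frac12(1-c_{n+1}^0)$. For such a solution, $(i)$ and $(ii)$ with $n$ waves fail for every $\beta>c_{n+1}^+$. Hence \eqref{beta} is optimal up to the value of $C_0$.

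\section{The unstable regime}\label{S8}

In this section $n=1$, the speed $c=c_1^0$ is fixed with $c^2<\frac{p-1}4$, and we omit the subscript $c$.

\subsection{The linearized flow}
Let $X^s=H^{1+s}\times H^s$, and write $\|\cdot\|_*$ for the norm of $X^{-1}=L^2\times H^{-1}$. On each $X^s$, the operator $\A=\partial_y\JJ\bL$ is a bounded perturbation of the skew-adjoint operator $\A_0+c\partial_y$, whose domain is $X^{s+2}$. So it generates a strongly continuous group. On $X$, this group fixes $\Q'$ and preserves $\qq$ and $\ip{\JJ\Q}{\cdot}$.

Linear instability in this range is known; see \cite{SS}, and \cite{LZ} for the general theory. We give a direct proof of what we need, based on the classical fixed point proof of Pontryagin's theorem.

\begin{lem}\label{lin}
There are $\lambda>0$ and $\bd Y_\pm\in\bigcap_sX^s$, with $\A\bd Y_\pm=\pm\lambda\bd Y_\pm$, such that the functionals $\pi_\pm=\ip{\bL\bd Y_\mp}{\cdot}$ satisfy
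\[
\pi_\pm\bd Y_\pm=1,\qquad\pi_\pm\bd Y_\mp=\pi_\pm\Q'=0,\qquad\pi_\pm\A=\pm\lambda\pi_\pm .
\]
Moreover, for some $\lambda_0>0$ and all $\bd h\in X$ and $t\ge0$,
\begin{gather}
\lambda_0\|\bd h\|^2\le\qq(\bd h)+\lambda_0^{-1}\big((\pi_+\bd h)^2+(\pi_-\bd h)^2+\ip{\bd h}{\bd Z_1}^2\big),\label{coer2}\\
\|e^{t\A}\bd h\|_*\lesssim e^{\lambda t}|\pi_+\bd h|+(1+t)\|\bd h\|_* .\label{growth}
\end{gather}
\end{lem}

\begin{proof}
Now $\qq(\Lambda\Q)=-m'(c)>0$. By \eqref{ker} and Lemma \ref{lor}$(ii)$, $\qq$ is Lorentzian on the invariant space $\{\JJ\Q\}^\perp/\R\Q'\simeq\R\times H$. The lines on which $\qq\le0$ are $\R(1,k)$, with $k$ in the closed unit ball of $H$. The operator $e^{t\A}$ acts on this ball by $k\mapsto k'/s'$, where $(s',k')=e^{t\A}(1,k)$ and $s'\ne0$. This map is weakly continuous, so it has a fixed point by the Schauder--Tychonoff theorem. The sets of fixed points for $t=1,\frac12,\frac14,\dots$ are weakly compact and nested, so they have a common point. By continuity, the corresponding line is invariant for all $t$.

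This line lifts to an invariant plane in $X$. So there is $\bd h\notin\R\Q'$ with $\ip{\JJ\Q}{\bd h}=0$ and $\A\bd h=\lambda\bd h+s\Q'$, for some real $\lambda$ and $s$. If $\lambda=0$, then $\bL\bd h=s\JJ\Q$, so $\bd h\in-s\Lambda\Q+\R\Q'$. Then $sm'(c)=0$ and $\bd h\in\R\Q'$, which is excluded. Hence $\lambda\ne0$, and $\bd h+\lambda^{-1}s\Q'$ is an eigenvector. The reflection $y\mapsto-y$ anticommutes with $\A$, so we may take $\lambda>0$ and we obtain both $\bd Y_\pm$. They lie in the domain of every power of $\A$, hence in every $X^s$.

The invariance of $\qq$ gives $\qq(\bd Y_\pm)=0$. By Lemma \ref{lor}$(iii)$ we can normalize $\ip{\bL\bd Y_+}{\bd Y_-}=1$, and the properties of $\pi_\pm$ follow. Since $\qq(\bd Y_+-\bd Y_-)=-2$, Lemma \ref{lor}$(i)$ gives \eqref{coer2}.

Suppose that $\pi_+\bd h=0$, and write $e^{t\A}\bd h=\bd k(t)+s(t)\Q'$ with $\ip{\bd k}{\bd Z_1}=0$. Then $\qq(\bd k)=\qq(\bd h)$, $\pi_+\bd k=0$ and $\pi_-\bd k=e^{-\lambda t}\pi_-\bd h$. So $\|\bd k(t)\|\lesssim\|\bd h\|$ by \eqref{coer2}, and $s'=\ip{\A\bd k}{\bd Z_1}=O(\|\bd h\|)$. Thus $e^{t\A}(1-\bd Y_+\pi_+)$ has norm $O(1+t)$ on $X^0$. It commutes with $\lambda_1-\A$, which is an isomorphism from $X^0$ onto $X^{-2}$ for large $\lambda_1$. So the same bound holds on $X^{-2}$, and on $X^{-1}$ by interpolation. This proves \eqref{growth}.
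\end{proof}

\subsection{Existence of trapped solutions}

\begin{lem}\label{exist}
If $\pi_+\bd h=0$ and $\eta=\|\bd h\|$ is small, there is $s\in[-2\eta,2\eta]$ such that the solution with datum $\Q+\bd h+s\bd Y_+$ stays within distance $C\eta$ of the translates of $\Q$ for all $t\ge0$.
\end{lem}

\begin{proof}
We may assume $\eta>0$, and we use a standard shooting argument. Let $\ph$ stay in $\U(\delta_*)$ on $[0,T]$, with $\delta_*$ small and fixed. With $\rho$ from Lemma \ref{mod}, put $\bd w=\ph(t,\cdot+\rho)-\Q$ and $y_\pm=\pi_\pm\bd w$. Then $\ip{\bd w}{\bd Z_1}=0$ and
\[
\partial_t\bd w=\A\bd w+(\rho'-c)(\Q'+\partial_y\bd w)-\partial_y\big(0,N(Q,w_1)\big).
\]
Pairing with $\bd Z_1$ and with $\bL\bd Y_\mp$, and using the conservation of $E+cP$, we get
\begin{equation}\label{ode}
|\rho'-c|\lesssim\|\bd w\|,\qquad|y_\pm'\mp\lambda y_\pm|\lesssim\|\bd w\|^{1+\nu},\qquad|\qq(\bd w)|\lesssim\|\bd w(0)\|^2+\|\bd w\|^{2+\nu}.
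\end{equation}
In particular $|y_-|\lesssim\|\bd w(0)\|+\sup_{[0,T]}\|\bd w\|^{1+\nu}$. Then \eqref{coer2} yields
\[
\sup_{[0,T]}\|\bd w\|\lesssim\|\bd w(0)\|+\sup_{[0,T]}|y_+| .
\]
For $|s|\le2\eta$ we have $|\rho(0)|+\|\bd w(0)\|\lesssim\eta$, and $y_+(0)=s+O(\eta^2)$ because $\pi_+\Q'=0$. So, as long as $|y_+|\le3\eta$, the solution exists and $\|\bd w\|\lesssim\eta$. By \eqref{ode}, during this time $|y_+|$ is increasing whenever $|y_+|\ge\eta$.

Let $O_\pm$ be the set of $s\in[-2\eta,2\eta]$ such that, for some $T\ge0$, we have $\ph\in\U(\delta_*)$ and $|y_+|<3\eta$ on $[0,T]$, and $\pm y_+(T)>\eta$. These two sets are disjoint by the last observation, they are relatively open by continuous dependence, and $\pm2\eta\in O_\pm$. Hence some $s$ belongs to neither. For this $s$, $|y_+|\le\eta$ for all $t\ge0$.
\end{proof}

\subsection{Comparison of trapped solutions}

\begin{lem}\label{cone}
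For every $\theta>0$ there is $\delta>0$ with the following property. If two solutions $\ph,\tilde\ph$ start within distance $\delta$ of $\Q$ and stay in $\U(\delta)$ for all $t\ge0$, then
\[
|\pi_+(\ph(0)-\tilde\ph(0))|\le\theta\,\|\ph(0)-\tilde\ph(0)\|_* .
\]
\end{lem}

\begin{proof}
Fix $T\ge1$, and let $\delta$ be small depending on $T$ and $\theta$. Put $x_0=\tilde x_0=0$, and $x_k=\rho(kT)$, $\tilde x_k=\tilde\rho(kT)$ for $k\ge1$. Define
\[
\bd d_k=\ph(kT,\cdot+x_k)-\tilde\ph(kT,\cdot+\tilde x_k).
\]
This sequence is bounded, and $\ip{\bd d_k}{\bd Z_1}=0$ for $k\ge1$.

For fixed $k$ and $0\le t\le T$, let $\bd\Phi(t)=\ph(kT+t,\cdot+x_k+ct)$ and $\xi=x_{k+1}-x_k-cT$. Define $\tilde{\bd\Phi}$ and $\tilde\xi$ in the same way. Since $|\rho(0)|+|\rho'-c|\lesssim\delta$, and likewise for $\tilde\rho$,
\[
\|\bd\Phi(t)-\Q\|+\|\tilde{\bd\Phi}(t)-\Q\|+|\xi|+|\tilde\xi|\le C_T\delta .
\]
The difference $\bd D=\bd\Phi-\tilde{\bd\Phi}$ solves $\partial_t\bd D=\A\bd D-\partial_y(0,V_*D_1)$, where
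\[
V_*=\int_0^1f'(\tilde\Phi_1+sD_1)\,ds-f'(Q),\qquad\|V_*\|_{L^\infty}\le C_T\delta^\nu .
\]
We have $\|\partial_y(0,V_*D_1)\|_*\le\|V_*\|_{L^\infty}\|\bd D\|_*$. Duhamel's formula and Gronwall's lemma give
\begin{equation}\label{duh}
\|\bd D(T)-e^{T\A}\bd d_k\|_*\le C_T\delta^\nu\|\bd d_k\|_* .
\end{equation}
Next, since $\partial_y$ maps $X$ into $X^{-1}$,
\[
\bd d_{k+1}=\bd D(T,\cdot+\xi)+\int_{\tilde\xi}^\xi\partial_y\tilde{\bd\Phi}(T,\cdot+s)\,ds=\bd D(T,\cdot+\xi)+(\xi-\tilde\xi)(\Q'+\bd e),\qquad\|\bd e\|_*\le C_T\delta .
\]
Pairing with $\bd Z_1$ gives $|\xi-\tilde\xi|\le C\|\bd D(T)\|_*$, and hence $\|\bd d_{k+1}\|_*\le C\|\bd D(T)\|_*$, with $C$ independent of $T$. Since $\pi_+\Q'=0$ and $\bL\bd Y_-$ lies in all Sobolev spaces, we also get $|\pi_+\bd d_{k+1}-\pi_+\bd D(T)|\le C_T\delta\|\bd D(T)\|_*$. With \eqref{duh} and \eqref{growth},
\begin{equation}\label{iter}
\begin{gathered}
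\|\bd d_{k+1}\|_*\le C_*\big(e^{\lambda T}|\pi_+\bd d_k|+(1+T)\|\bd d_k\|_*\big),\\
|\pi_+\bd d_{k+1}-e^{\lambda T}\pi_+\bd d_k|\le C_T\delta^\nu\|\bd d_k\|_* ,
\end{gathered}
\end{equation}
where $C_*$ does not depend on $T$.

We may assume $\theta\le1/(4C_*)$. Choose $T$ with $e^{\lambda T}\ge4$ and $\theta e^{\lambda T}\ge1+T$, and then $\delta$ with $C_T\delta^\nu\le\theta$. If $|\pi_+\bd d_k|\ge\theta\|\bd d_k\|_*$, then \eqref{iter} gives
\[
|\pi_+\bd d_{k+1}|\ge\tfrac12e^{\lambda T}|\pi_+\bd d_k|,\qquad\|\bd d_{k+1}\|_*\le2C_*e^{\lambda T}|\pi_+\bd d_k|\le\theta^{-1}|\pi_+\bd d_{k+1}| .
\]
So $|\pi_+\bd d_0|>\theta\|\bd d_0\|_*$ would imply $|\pi_+\bd d_k|\ge2^k|\pi_+\bd d_0|\to\infty$, which is impossible.
\end{proof}

\subsection{End of the proof of Theorem \ref{MT3}}
Let $X_{cs}=\ker\pi_+$. Let $\delta_1\le\delta_0$ be given by Lemma \ref{cone} for some $\theta\le(2\|\bd Y_+\|)^{-1}$, and take $\eta_0$ much smaller than $\delta_1$. Suppose that the data $\Q+\bd h+s\bd Y_+$ and $\Q+\tilde{\bd h}+\tilde s\bd Y_+$ are as in the theorem, and that both solutions stay in $\U(\delta_1)$ for all $t\ge0$. Lemma \ref{cone} gives
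\begin{equation}\label{lip}
|s-\tilde s|\le2\theta\|\bd h-\tilde{\bd h}\| .
\end{equation}
So for each $\bd h$ there is at most one such $s$. Lemma \ref{exist} provides one, which we call $\Gamma(\bd h)$, and Theorem \ref{MT} applies to the corresponding solution. This proves $(a)$. A solution that stays in $\U(\delta_1)$ throughout its forward lifespan is global, so $(b)$ follows as well. By \eqref{lip}, $\Gamma$ is Lipschitz. Finally, take $\tilde{\bd h}=0$ and $\tilde s=0$. By Lemmas \ref{exist} and \ref{cone}, \eqref{lip} holds with $\theta$ arbitrarily small when $\bd h\to0$. Thus $\Gamma(\bd h)=o(\|\bd h\|)$. \qed

\appendix

\section{Proof of the virial identities}\label{app}

For smooth bounded $\psi$ and $U$ with bounded derivatives, and for $k\in H^3$, integration by parts gives
\begin{equation}\label{ibp}
\int\psi k\,(-k'''+Uk')=-\frac12\int\Big(3\psi'(k')^2+\big((\psi U)'-\psi'''\big)k^2\Big).
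\end{equation}

\subsection{Proof of Lemma \ref{virial}}
Write \eqref{equ} as $\partial_t\bd u=\A_0\bd u+\bd B$, and note that $\bd B\in C(I;X)$. If $\bd u$ and $\bd B$ are smooth in $x$, then \eqref{ibp} with $U=1$ shows that $\frac d{dt}\int\psi u_1u_2$ equals the first line of the right-hand side of \eqref{vir} plus $\ip{\psi\JJ\bd u}{\bd B}$. All these terms are continuous for the topology of $X$, so the general case follows by mollification in $x$.

Let $\tilde F=F(R+u_1)-F(R)-f(R)u_1$. Then
\[
\partial_x\tilde F=\big(f(R+u_1)-f(R)\big)\partial_xu_1+N(R,u_1)\,\partial_xR,\qquad W(R,u_1)=u_1\big(f(R+u_1)-f(R)\big)-\tilde F .
\]
Therefore the nonlinear part of $\ip{\psi\JJ\bd u}{\bd B}$ is
\[
\int\partial_x(\psi u_1)\big(f(R+u_1)-f(R)\big)=\int\partial_x\psi\,W(R,u_1)-\int\psi\,\partial_xR\,N(R,u_1).
\]
This proves \eqref{vir}. \qed

\subsection{Proof of Lemma \ref{dual}}
Write $c=c^0$, $\psi=\omega_A\mu$ and $\LL=-\partial_y^2+U$. We have
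\[
\bL\JJ\partial_y\bd z=\big(\LL z_2'+c(z_1+cz_2)',\ (z_1+cz_2)'\big).
\]
By \eqref{ibp},
\begin{equation}\label{A2}
\ip{\psi\JJ\bd z}{\bL\JJ\partial_y\bd z}=-\frac12\int\Big(\psi'(z_1+cz_2)^2+3\psi'(z_2')^2+\big((\psi U)'-\psi'''\big)z_2^2\Big).
\end{equation}
From $Q'=-\mu Q$ we get $Q'''=(3\mu\mu'-\mu''-\mu^3)Q$. On the other hand, $\LL Q'=0$ means that $Q'''=-\mu UQ$. So $\mu U-\mu''=\mu^3-3\mu\mu'$, and
\[
3\mu'(z_2')^2+\big((\mu U)'-\mu'''\big)z_2^2=3\mu'(z_2'+\mu z_2)^2-3\big(\mu\mu'z_2^2\big)' .
\]
Insert this in \eqref{A2} and integrate the last term by parts. The terms in which $\omega_A$ is not differentiated add up to
\[
-\frac12\int\omega_A\,\mu'\Big((z_1+cz_2)^2+3(z_2'+\mu z_2)^2\Big).
\]
The other terms have the size stated in the lemma, because $|\omega_A^{(k)}|\lesssim A^{-1}\omega_A$ for $k=1,2,3$. Removing the factor $\omega_A$ from the last integral produces an error of the same size, since $(1-\omega_A)\mu'\le A^{-2}y^2\mu'\lesssim A^{-2}\omega_A$. \qed

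\begin{thebibliography}{99}

\bibitem{AE} V. Alvarez and A. Esfahani, \emph{Multi-solitons of one-dimensional Boussinesq equation}, arXiv:2406.17498.

\bibitem{BCDM} J. Bae, S. Cuccagna, D. Del Santo and M. Maeda, \emph{The asymptotic stability of the stable solitons of the generalized good Boussinesq equation}, arXiv:2610.25939.

\bibitem{BGS} F. B\'ethuel, P. Gravejat and D. Smets, \emph{Stability in the energy space for chains of solitons of the one-dimensional Gross--Pitaevskii equation}, Ann. Inst. Fourier 64 (2014), 19--70.

\bibitem{BS} J. L. Bona and R. L. Sachs, \emph{Global existence of smooth solutions and stability of solitary waves for a generalized Boussinesq equation}, Comm. Math. Phys. 118 (1988), 15--29.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{HM} J. Holmer and N. Malik, \emph{Direct virial estimates and asymptotic stability of gray solitons}, arXiv:2611.40174.

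\bibitem{JLZ} J. Jin, Z. Lin and C. Zeng, \emph{Dynamics near the solitary waves of the supercritical gKdV equations}, J. Differential Equations 267 (2019), 7213--7262.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022), 2133--2167.

\bibitem{LOWX} B. Li, M. Ohta, Y. Wu and J. Xue, \emph{Instability of the solitary waves for the generalized Boussinesq equations}, SIAM J. Math. Anal. 52 (2020), 3192--3221.

\bibitem{LWZ} X. Li, J. Wang and J. Zhang, \emph{Global dynamics of even solutions to the generalized Boussinesq equation}, arXiv:2609.39356.

\bibitem{LZ} Z. Lin and C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022), no. 1347.

\bibitem{Linares} F. Linares, \emph{Global existence of small solutions for a generalized Boussinesq equation}, J. Differential Equations 106 (1993), 257--293.

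\bibitem{Liu} Y. Liu, \emph{Instability of solitary waves for generalized Boussinesq equations}, J. Dynam. Differential Equations 5 (1993), 537--558.

\bibitem{Martel} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006), 759--781.

\bibitem{MaMe} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. 341 (2008), 391--427.

\bibitem{MMT1} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002), 347--373.

\bibitem{MMT2} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations}, Duke Math. J. 133 (2006), 405--466.

\bibitem{Mau} C. Maul\'en, \emph{Asymptotic stability manifolds for solitons in the generalized good Boussinesq equation}, J. Math. Pures Appl. 177 (2023), 260--328.

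\bibitem{MM} C. Maul\'en and C. Mu\~noz, \emph{On asymptotic stability of stable Good Boussinesq solitary waves}, arXiv:2501.13649.

\bibitem{Merle} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001), 555--578.

\bibitem{Miz} T. Mizumachi, \emph{Asymptotic stability of small solitary waves to 1D nonlinear Schr\"odinger equations with potential}, J. Math. Kyoto Univ. 48 (2008), 471--497.

\bibitem{MPP} C. Mu\~noz, F. Poblete and J. C. Pozo, \emph{Scattering in the energy space for Boussinesq equations}, Comm. Math. Phys. 361 (2018), 127--141; erratum (2025).

\bibitem{NS} K. Nakanishi and W. Schlag, \emph{Invariant manifolds around soliton manifolds for the nonlinear Klein--Gordon equation}, SIAM J. Math. Anal. 44 (2012), 1175--1210.

\bibitem{SS} M. Stanislavova and A. Stefanov, \emph{Linear stability analysis for travelling waves of second order in time PDE's}, Nonlinearity 25 (2012), 2625--2654.

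\end{thebibliography}

\end{document}
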